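\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{NN}[thm]{}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\F}{\mathcal F}
\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}

\title{Conjugacy theorems for automorphisms and amenable group actions on separable $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

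\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an arbitrary separable $C^*$-algebra and let $\cZ_0$ be the stably projectionless analogue of the Jiang--Su algebra $\cZ$. We show that asymptotically unitarily equivalent automorphisms of $A$ with a weak form of the Rokhlin property become outer conjugate on $A\otimes\cZ_0\otimes\cK$. Simplicity, nuclearity and the UCT are not assumed, and the statement is false with $\cZ$ in place of $\cZ_0$. With the Razak--Jacelon algebra $\cW$ in place of $\cZ_0$, we prove the analogue of Ocneanu's theorem for all countable amenable groups $G$ and all separable $C^*$-algebras. When $A$ is simple and nuclear, the $\cZ_0$-stabilized actions with this Rokhlin type property are classified by $KK^G$ and the action on the cone of traces. Finally, strongly outer actions of a torsion free amenable group on $\cW\otimes\cK$ are classified by the way they scale the trace.
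\end{abstract}

\section{Introduction}

Let $\af$ and $\bt$ be asymptotically unitarily equivalent automorphisms of a separable $C^*$-algebra $A$, both with the Rokhlin property. Building on \cite{EvK}, Kishimoto \cite{K} proved for unital simple $A\mathbb T$-algebras of real rank zero that
\begin{equation}\label{int}
\af=\Ad u\circ\sigma\circ\bt\circ\sigma^{-1}
\end{equation}
for some unitary $u$ and some approximately inner automorphism $\sigma$. Matui \cite{M} extended this to simple nuclear UCT algebras of tracial rank zero, and Lin \cite{L} to those of tracial rank one. Actions of amenable groups have since been classified on Kirchberg algebras by Gabe and Szab\'o \cite{GS2}, and on unital stably finite classifiable algebras by Gardella \cite{Gar}, under the appropriate outerness assumptions. For stably projectionless algebras, the closest results are those of Nawata on the Razak--Jacelon algebra $\cW$ (\cite{N1}, \cite{N2}, \cite{N3}, \cite{N4}).

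These results concern algebras whose fine structure is known. The theorem of Connes and Ocneanu \cite{O} is different in this respect. It applies to every McDuff factor with separable predual, injective or not. This suggests three questions. 1) Is there a form of Kishimoto's theorem which is valid for every separable $C^*$-algebra? 2) Is there a form of Ocneanu's theorem, for all amenable groups, in the same generality? 3) Can actions on stably projectionless simple nuclear algebras, including those which scale traces, be classified by $KK$-theory and traces?

For the first question, some modification of (\ref{int}) is necessary: we show that it fails for a unital non-simple AH-algebra which absorbs the universal UHF-algebra (\ref{example}). The obstruction is a determinant, and it persists after tensoring with $\cZ$. We use instead the algebra $\cZ_0$ of \cite{GL}. Tensoring with $\cZ_0\otimes\cK$ changes neither the ideals, nor the cone of traces, nor the $KK$-class. We prove that (\ref{int}) holds on $A\otimes\cZ_0\otimes\cK$ for \emph{every} separable $A$ (\ref{MT1}). The main difficulty in \cite{L} is to control the length of a homotopy. We need no such control, because a long homotopy can be carried out in a corner of $\cZ_0$ of correspondingly small trace.

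Our Rokhlin type hypothesis is called property (R). It follows from the Rokhlin property, from absorption of the Bernoulli shift on $\cZ$, and in the usual situations from strong outerness (\ref{examples}). For the second question, we prove that two actions with property (R) which agree modulo approximately inner automorphisms become cocycle conjugate on $A\otimes\cW\otimes\cK$ (\ref{MT2}). Again $A$ is any separable $C^*$-algebra. The simple nuclear monotracial case is due to Nawata \cite{N2}.

For the third question, we show that actions with property (R) on simple separable nuclear algebras are classified, after tensoring with $\cZ_0\otimes\cK$, by their $KK^G$-classes and their cones of traces (\ref{MT4}). The group may have torsion, the cone and the action on it are arbitrary, and the UCT is not needed. Unlike in \cite{Gar}, there is no compatibility condition between the two invariants. Before stabilization, actions can carry further invariants, such as the pairing of $K_0$ with traces, and we do not classify them in general. We do so for strongly outer actions of torsion free amenable groups on $\cW\otimes\cK$ (\ref{MT3}); compare \cite{N1} for trace scaling automorphisms and \cite{N3} for a class of elementary amenable groups.

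Several ideas come from earlier work. Separating a small corner which carries the $K$-theory from a large part which factors through $\cW$ goes back to Gong and Lin \cite{GL}. Our homotopy lemma is an equivariant relative of the homotopy rigidity theorem of \cite{CDS} for simple nuclear $\cZ_0$-stable algebras, and it uses the shift argument of \cite{LP}. Property (R) is modelled on the isometric shift absorption of \cite{GS2}. The path in \ref{exist} is suggested by Razak's building blocks \cite{Ra}. In Section 7 we use the compression argument of \cite{DE} and, as in \cite{Sch}, the $KK$-theory of sequence algebras.

Section 2 fixes notation and states the results we quote. Section 3 introduces property (R). Section 4 contains the uniqueness results and the homotopy lemma. The three questions are answered in Sections 5, 6 and 7.

\section{Preliminaries}

\begin{df}\label{conv}
Throughout, $G$ is a countable discrete amenable group, $\otimes$ is the minimal tensor product, and $\Ad u(a)=uau^*$. Unitary equivalences are implemented by multipliers. A \emph{$G$-algebra} is a separable $C^*$-algebra with an action of $G$. The actions on $A$ and $B$ are denoted by $\af$ and $\bt$, and so are the actions they induce. A \emph{cocycle conjugacy} is an isomorphism $\sigma:A\to B$ together with a $\bt$-cocycle $(u_g)$ in $U(M(B))$ such that $\sigma\af_g\sigma^{-1}=\Ad u_g\circ\bt_g$. For $G=\Z$ this is outer conjugacy.

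The algebras $\cK$, $\cZ$, $\cW$ and $\cZ_0$ carry the trivial action when they appear as auxiliary tensor factors. The algebra $\cK(\ell^2G)$ carries $\Ad\lambda$, where $\lambda$ is the left regular representation. Put $B^s=B\otimes\cK$ and $\cK_G=\cK(\ell^2G)\otimes\cK$. A $G$-algebra of the form $B=B_0\otimes\cK_G$ is called \emph{saturated}. In that case we identify $B^s$, $B\otimes\cK(\ell^2G)$ and $B\otimes\cK_G$ equivariantly with $B$, by Fell's absorption principle. If the action is forgotten, each identification is inverse to a corner embedding up to approximate unitary equivalence.

For a $\bt$-cocycle $u$, the unitary $U=\sum_gu_g\otimes e_{g,g}$ satisfies
\begin{equation}\label{untwist}
\bt_g(U)=(u_g^*\otimes1)U.
\end{equation}
Thus a cocycle conjugacy $(\sigma,u)$ gives an equivariant isomorphism $\Ad U^*\circ(\sigma\otimes\id)$ from $A\otimes\cK_G$ to $B\otimes\cK_G$.
\end{df}

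\begin{df}
Put $B_\infty=\ell^\infty(B)/c_0(B)$, and let $F(B)=(B_\infty\cap B')/\mathrm{Ann}(B)$ be the central sequence algebra. As a $G$-$C^*$-algebra it is unchanged by stabilization and by cocycle perturbation. It maps unitally and equivariantly into $F(B\otimes C)$ for every $G$-algebra $C$. We say that $B$ is \emph{equivariantly $\cZ$-stable} if $\cZ$ embeds unitally into $F(B)^G$.

Write $B^s_\infty=(B^s)_\infty$. Let $D\subset F(B)$ and $C\subset B^s_\infty$ be separable invariant subalgebras with $1\in D$. Passing to a sufficiently fast subsequence in the representatives of $D$ gives an equivariant homomorphism
\begin{equation}\label{reindex}
D\otimes_{\max}C\to B^s_\infty\quad\text{with}\quad 1\otimes c\mapsto c.
\end{equation}
\end{df}

\begin{df}
Denote by $H(A,B)$ the set of equivariant homomorphisms $A\to B^s_\infty$. An equivariant homomorphism $A\to B^s$ is regarded as a constant sequence. For $\phi,\psi\in H(A,B)$, write $\phi\lesssim\psi$ if there is an invariant contraction $v\in B^s_\infty$ with
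\begin{equation}\label{sub}
v\phi(a)=\psi(a)v\quad\text{and}\quad v^*v\phi(a)=\phi(a)\quad\text{for all }a\in A.
\end{equation}
Write $\phi\sim\psi$ if $v$ can be chosen so that also $vv^*\psi(a)=\psi(a)$ (compare \cite{Ga}). If $v$ is not required to be invariant, we write $\lesssim_0$ and $\sim_0$; these make sense for arbitrary homomorphisms. The direct sum is denoted by $\phi+\psi$. The $\sim$-classes form an abelian monoid.

For a sequence $N=(N_n)$ of positive integers, $N\phi$ is obtained by repeating the $n$-th term of $\phi$ diagonally $N_n$ times. If $D$ is nuclear and $\theta\in H(D,D')$, the termwise tensor product $\phi\otimes\theta$ belongs to $H(A\otimes D,B\otimes D')$. This product respects $\sim$, $\lesssim$ and sums in both variables, and $(N\phi)\otimes\theta\sim\phi\otimes N\theta$.

We call $\phi$ \emph{stationary} if it is $\sim$-equivalent to its reindexing along every map $\N\to\N$ which tends to infinity.
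\end{df}

\begin{lem}\label{basic}
Let $\phi,\psi\in H(A,B)$.

{\rm(1)} To prove $\phi\lesssim\psi$ or $\phi\sim\psi$, it suffices to find contractions $v\in M(B^s)_\infty$ which satisfy the defining relations and $(\bt_g(v)-v)\phi(a)=0$ to within any given $\ep$, for any given finite sets of $a$ and $g$.

{\rm(2)} $\phi\lesssim\psi$ if and only if $\psi\sim\phi+\chi$ for some $\chi\in H(A,B)$.

{\rm(3)} If $\phi\sim\psi$, then $\psi=\Ad(e^{ih_1}e^{ih_2})\circ\phi$ for some invariant selfadjoint $h_1,h_2\in B^s_\infty$.

{\rm(4)} If $B$ is equivariantly $\cZ$-stable and $k\phi\lesssim l\psi$ for some integers $k>l$, then $\phi\lesssim\psi$.
\end{lem}

\begin{proof}
(1) Replace $v$ by $v\phi(e)$, where $e$ is taken beforehand from an approximately invariant approximate unit of $A$. Then apply a diagonal sequence argument.

(2) If $v$ satisfies (\ref{sub}), then $vv^*$ commutes with $\psi(A)$ and $(vv^*)^2\psi(a)=vv^*\psi(a)$. So $\chi=(1-vv^*)\psi$ is an equivariant homomorphism, and the row $(v,\,1-vv^*)$ implements $\phi+\chi\sim\psi$. The converse is clear.

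(3) Let $v$ implement $\phi\sim\psi$. Choose an isometry $s\in M(\cK)_\infty$ such that $s^*$ annihilates $C^*(v,\phi(A),\psi(A))$. The elements $w_1=s|v|$ and $w_2=sv^*$ have square zero. Hence
\[
u_i=w_i-w_i^*+(1-w_i^*w_i-w_iw_i^*)^{1/2}
\]
are invariant unitaries in $1+B^s_\infty$ with spectrum in the closed right half plane. They satisfy $\Ad u_1\circ\phi=\Ad s\circ\phi=\Ad u_2\circ\psi$.

(4) Let $C\subset B^s_\infty$ be separable and invariant, containing $\phi(A)$, $\psi(A)$ and the entries of a matrix which implements $k\phi\lesssim l\psi$. Let $E$ be the algebra of invariant elements of $M_2(\tilde C)$ which commute with the range of $\diag(\phi,\psi)$, modulo those which annihilate it. Then $k[e_{1,1}]\le l[e_{2,2}]$ in the Cuntz semigroup of $E$. The Cuntz semigroup of $E\otimes\cZ$ is almost unperforated \cite{Ror}, so $e_{1,1}\otimes1$ is equivalent to a subprojection of $e_{2,2}\otimes1$. Lift the partial isometry, multiply it by $\phi(e)$ as in (1), and apply (\ref{reindex}) with $D=\cZ$. Now (1) applies.
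\end{proof}

We use Szab\'o's intertwining theorems in the following form.

\begin{thm}\label{intertwine}
{\rm(1)} If $\phi\in H(A,B)$ is stationary, there is an equivariant homomorphism $\Phi:A\otimes\cK_G\to B\otimes\cK_G$ with $\Phi\sim\phi\otimes\id$.

{\rm(2)} Let $A$ and $B$ be saturated. If $\Phi:A\to B$ and $\Psi:B\to A$ are equivariant homomorphisms with $\Psi\Phi\sim\id_A$ and $\Phi\Psi\sim\id_B$, then there is a cocycle conjugacy whose isomorphism is approximately unitarily equivalent to $\Phi$.
\end{thm}

\begin{proof}
By \ref{basic}(3), all the equivalences are implemented by approximately invariant unitaries in the unitizations. So (2) is the two-sided intertwining theorem of \cite[Section 4]{Sz1}. In (1), Theorem 4.10 of \cite{Sz1} gives a unitary $w\in1+B^s_\infty$ such that $\Ad w\circ\phi$ and $u_g=w\bt_g(w^*)$ are constant sequences. By (\ref{untwist}), $U^*(w\otimes1)$ is invariant, and it conjugates $\phi\otimes\id$ to a constant sequence.
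\end{proof}

\begin{df}\label{WZ}
The algebras $\cW$ and $\cZ_0$ are simple, separable, nuclear, $\cZ$-stable and stably projectionless. Each has a unique tracial state and no unbounded traces. They are $KK$-equivalent to $0$ and $\mathbb C$, respectively. One has $\cW\otimes\cW\cong\cW$ and $\cZ_0\otimes\cZ_0\cong\cZ_0$ (\cite{EGLN}, \cite{GL}).

Let $D,D'\in\{\cW,\cZ_0\}$. By Robert's theorem (\cite{Rob}; see also \cite{GL}), non-zero homomorphisms $D\to D'\otimes\cK$ are classified up to approximate unitary equivalence by the map on $K_0$ and the number $r>0$ by which they multiply the trace. All such pairs occur, and for $r=1$ the range can be taken in $D'$. Moreover, $\cW\otimes\cK$ has a continuous group of automorphisms $(\theta_r)_{r>0}$, where $\theta_r\theta_s=\theta_{rs}$ and $\theta_r$ multiplies the trace by $r$ (\cite{KK}, \cite{Rob}). We also write $\theta_r$ for its restriction to $\cW$.

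Fix trace preserving homomorphisms $p:\cZ_0\to\cW$ and $j:\cW\to\cZ_0$, and put $\omega_r=(j\otimes\id_\cK)\theta_rp$. Let $\iota_r:\cZ_0\to\cZ_0\otimes\cK$ induce the identity on $K_0$ and multiply the trace by $r$. From now on $r$ and $s$ may be \emph{sequences} of positive numbers, so that $\theta_r\in H(\cW,\cW)$ and $\omega_r,\iota_r\in H(\cZ_0,\cZ_0)$. Robert's theorem gives $N\theta_r\sim\theta_{Nr}$, $N\omega_r\sim\omega_{Nr}$, $\iota_1\sim\id$ and
\begin{equation}\label{arith}
\omega_r+\omega_s\sim\omega_{r+s},\qquad \iota_r+\omega_s\sim\iota_{r+s},\qquad \iota_r\lesssim\omega_{2r}.
\end{equation}
In the last relation the complement induces $-1$ on $K_0$. Composing with $p$ on one side and with $(j\otimes\id)\theta_r$ on the other, we also see that
\begin{equation}\label{transfer}
\phi\otimes\id_\cW\lesssim\psi\otimes\theta_s\quad\text{implies}\quad\phi\otimes\omega_r\lesssim\psi\otimes\omega_{rs},
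\end{equation}
and likewise for $\sim$.
\end{df}

\section{A Rokhlin property up to small rank}

\begin{df}\label{DR}
A $G$-algebra $B$ has \emph{property {\rm(R)}} if, for every finite set $K\subset G$ containing $1$ and every $\ep>0$, there are integers $1\le n\le m\le(1+\ep)n$ and a finitely supported family $(x_g)_{g\in G}$ in $M_{m,n}(F(B))$ such that, for all $s\in K$,
\begin{gather}
\sum_gx_g^*x_g=1_n,\label{R1}\\
\bt_s(x_g)^*x_h=0\quad\text{whenever }h\ne sg,\label{R2}\\
\Big\|\sum_g(\bt_s(x_g)-x_{sg})^*(\bt_s(x_g)-x_{sg})\Big\|<\ep.\label{R3}
\end{gather}
This property passes to cocycle perturbations and to $B\otimes C$ for every $G$-algebra $C$.

If $B$ is simple and has a non-zero densely defined lower semicontinuous trace $\tau$ which is unique up to scalars, we call $\bt$ \emph{strongly outer} if $\bt_g$ is outer on $\pi_\tau(B)''$ for all $g\neq1$. Denote by $\gamma$ the Bernoulli action on $\Gamma=\bigotimes_G\cZ$.
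\end{df}

\begin{prop}\label{examples}
Property {\rm(R)} holds in each of the following cases.

{\rm(1)} $G=\Z$, $B$ is unital, and $\bt$ has the Rokhlin property.

{\rm(2)} $\bt$ is cocycle conjugate to $\bt'\otimes\gamma$ for some action $\bt'$.

{\rm(3)} $B$ is simple, nuclear and $\cZ$-stable with a unique trace up to scalars, and $\bt$ is strongly outer.
\end{prop}

By \cite[Corollary B]{Gar}, case (2) includes all strongly outer actions on unital stably finite simple separable nuclear $\cZ$-stable algebras.

\begin{proof}
(1) Fix $n$, and let $q_0,\dots,q_n$ be the diagonal minimal projections of $M_{n+1}$. The space of isometries in $M_{n+1,n}$ is connected. So there is a continuous $1$-periodic path $y(t)$ in it which is constant near $0$ and satisfies $q_ly(t)=0$ for $t$ near $l/(n+1)$.

For large $M_1$ and $M_2=M_1+1$, the Rokhlin property gives projections $e_{i,j}\in F(B)$, where $i=1,2$ and $0\le j<M_i$, with sum $1$ and with $\bt(e_{i,j})=e_{i,j+1}$ for $j<M_i-1$. Give $(i,j,l)$ the label $j$ if $j/M_i<l/(n+1)$, and the label $j-M_i$ otherwise. Let $x_g$ be the sum of $e_{i,j}\otimes q_ly(j/M_i)$ over the triples with label $g$. Then (\ref{R1}) holds.

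The labels jump only where the coefficients vanish. Also $x_g=\bt^g(e_{1,0}+e_{2,0})\otimes y(0)$ when $|g|/M_1$ is small. Hence, for $s\in K$, the element $\bt^s(x_g)$ is obtained from $x_{g+s}$ by replacing $y(j/M_i)$ by $y((j-s)/M_i)$. This gives (\ref{R2}) and (\ref{R3}).

For (2) and (3) we use equivariant property (SI), which originates in \cite{MS}. Let $B$ be as in (3), let $M=\pi_\tau(B)''$, and form central sequence algebras along a free ultrafilter $\omega$. The following is proved in \cite{Sz2}. There is an equivariant surjection $F_\omega(B)\to M_\omega$ whose kernel $J$ is a $G$-$\sigma$-ideal. In particular, equivariant homomorphisms from separable algebras into $M_\omega$ have equivariant contractive order zero lifts. If $e$ and $f$ are invariant positive contractions with $e,1-f\in J$, then there is an invariant $w$ with $w^*w=e$ and $fw=w$.

Apply this $n$ times with $e=1-f$, each time subtracting the preceding $w_iw_i^*$ from $f$. We obtain invariant $w_i$ with $fw_i=w_i$ and $w_i^*w_j=\dt_{i,j}(1-f)$. Appending the row $(w_1,\dots,w_n)$ to $1_n$ gives an invariant matrix
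\begin{equation}\label{SI}
y\in M_{n+1,n}(F_\omega(B))\quad\text{with}\quad y^*fy=1_n.
\end{equation}

(2) A selfadjoint element of $\cZ$ with diffuse spectral measure generates, together with its translates, an invariant commutative subalgebra of $\Gamma$ on which the action is essentially free for the trace. Let $\dt>0$. By the Rokhlin lemma of \cite{OW} and regularity of the measure, there are finitely many arbitrarily invariant finite sets $F_i\subset G$ and positive contractions $b_i$ such that the elements $\gamma_g(b_i)$, $g\in F_i$, are mutually orthogonal and $\sum_i|F_i|\tau(b_i^2)>1-\dt$.

Choose $r_i:G\to[0,1]$ such that $K\,\mathrm{supp}(r_i)\subset F_i$, $|r_i(sg)-r_i(g)|<\dt$ for $s\in K$, and $r_i=1$ on at least $(1-\dt)|F_i|$ points. The elements $c_g=\sum_ir_i(g)\gamma_g(b_i)$ satisfy (\ref{R2}), and (\ref{R3}) with $\dt^2$ in place of $\ep$. The contraction $f=\sum_gc_g^2$ is $K$-invariant to within $2\dt$, and $\tau(f)>1-2\dt$.

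Now let $K$ increase to $G$ and $\dt$ decrease to $0$, placing the successive families in successive factors of $\Gamma\cong\Gamma^{\otimes\infty}$. Then (\ref{SI}) applies to the resulting sequence $f$. At a sufficiently late index along $\omega$, the elements $x_g=c_gy(y^*fy)^{-1/2}$ of $M_{n+1,n}(\Gamma)$ satisfy (\ref{R1})--(\ref{R3}). Since $\Gamma$ embeds unitally and equivariantly into $F(\Gamma)$, this proves (2).

(3) By \cite{O}, the action on the injective factor $M$ absorbs the weak closure of $\gamma$. So $\Gamma$ embeds unitally and equivariantly into $M_\omega$. Let $\rho:\Gamma\to F_\omega(B)$ be an equivariant order zero lift. Its square root satisfies $\rho^{1/2}(a)^*\rho^{1/2}(b)=\rho(a^*b)$. Take $(x_g)$ in $M_{n+2,n+1}(\Gamma)$ from (2), and take $y$ as in (\ref{SI}) for $f=\rho(1)$. Then the elements $\rho^{1/2}(x_g)y$ satisfy (\ref{R1})--(\ref{R3}). A subsequence gives such a family over $F(B)$.
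\end{proof}

\begin{df}
We say that $\phi,\psi\in H(A,B)$ have \emph{equal rank}, and write $\phi\asymp\psi$, if for every $\ep>0$ there are $1\le n\le m\le(1+\ep)n$ with $n\phi\lesssim m\psi$ and $n\psi\lesssim m\phi$. This is an equivalence relation which respects sums.
\end{df}

\begin{lem}\label{average}
Suppose that $B$ has property {\rm(R)}, and let $\phi,\psi\in H(A,B)$ with $\phi\lesssim_0\psi$. Then, for every $\ep>0$, there are $1\le n\le m\le(1+\ep)n$ such that
\[
n(\phi\otimes1_\cZ)\lesssim m(\psi\otimes1_\cZ)\quad\text{in }H(A,B\otimes\cZ).
\]
If $B$ is equivariantly $\cZ$-stable, then $n\phi\lesssim m\psi$. In that case $\phi\sim_0\psi$ implies $\phi\asymp\psi$.
\end{lem}

\begin{proof}
Fix any $n<m$. We first show that, over $F(B)\otimes\cZ$, the families in \ref{DR} can be taken of this one size $m\times n$ for all $K$ and all tolerances. Take a family $(x_g')$ of size $m'\times n'$ with $m'/n'<m/n$. We need a finite number of elements to which $(x'_g)$ can be applied inside $M_{m,n}(\cZ)$.

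Choose a real $t$ with $n/n'<t<m/m'$. By the divisibility and strict comparison of $\cZ$ \cite{Ror}, there is a countably generated Hilbert $\cZ$-module $X$ of dimension $t$ such that $X^{m'}$ embeds isometrically into $\cZ^m$ and $\cZ^n$ embeds isometrically into $X^{n'}$. Since $\cZ^n$ is finitely generated and projective, every bounded module map defined on it is adjointable. Let $x_g$ be the composition
\[
F(B)\otimes\cZ^n\to F(B)\otimes X^{n'}\xrightarrow{\;x_g'\otimes1\;}F(B)\otimes X^{m'}\to F(B)\otimes\cZ^m.
\]
The two outer maps are invariant and preserve inner products. So $(x_g)$ is a family in $M_{m,n}(F(B)\otimes\cZ)$ which satisfies (\ref{R1})--(\ref{R3}).

Let $v$ satisfy (\ref{sub}). Since $\phi$ and $\psi$ are equivariant, so does each $v_g=\bt_g(v)$. Using (\ref{reindex}), put $V=\sum_gx_gv_g$. Then $V$ intertwines $n(\phi\otimes1)$ and $m(\psi\otimes1)$. By (\ref{R2}),
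\[
V^*V=\sum_gx_g^*x_g\,v_g^*v_g.
\]
So $V$ is a contraction and $V^*V$ acts as the identity on $n(\phi\otimes1)$. For $s\in K$, put $d_g=\bt_s(x_g)-x_{sg}$. Then $\bt_s(V)-V=\sum_gd_gv_{sg}$, and $d_g^*d_h=0$ for $g\ne h$ by (\ref{R2}). Hence $\|\bt_s(V)-V\|^2\le\|\sum_gd_g^*d_g\|$, which is as small as we please. Now \ref{basic}(1) gives the first statement. The second follows by applying (\ref{reindex}) with $D=\cZ$ to each $V$.
\end{proof}

\section{Homotopy lemmas without control of length}

\begin{df}\label{Dflex}
A $G$-algebra $A$ is \emph{flexible} if $N\id_A+\id_A\sim N\id_A$ for some sequence $N$. By \ref{basic}(3), for all finite sets $\F\subset A$ and $K\subset G$ and every $\ep>0$, there are then an integer $k$ and a norm continuous path of unitaries $(z_t)_{t\in[0,1]}$ in $1+M_{k+1}(A^s)$ with $z_0=1$ such that
\begin{equation}\label{flex}
\|\af_s(z_t)-z_t\|<\ep,\qquad\|z_1\diag(a,\dots,a,0)z_1^*-\diag(a,\dots,a,a)\|<\ep
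\end{equation}
for all $s\in K$, $t\in[0,1]$ and $a\in\F$.

For every $A$, the algebra $A\otimes\cW$ is flexible. Indeed, for $w\in\cW$,
\[
\|\theta_{n+1}(w)-\theta_n(w)\|=\|\theta_{1+1/n}(w)-w\|\to0.
\]
\end{df}

\begin{lem}\label{cancel}
Let $A$ be flexible, let $B$ be equivariantly $\cZ$-stable, and let $\phi\asymp\psi$ in $H(A,B)$. Suppose that for every $d\ge1$ there is $\dt\in H(A,B)$ with $d\dt\asymp\psi$. Then $\phi\sim\psi$.
\end{lem}

\begin{proof}
Given $\F$, $K$ and $\ep$, take $k$ and $z_1$ as in (\ref{flex}). Choose $d>3k$ and $\dt$ with $d\dt\asymp\psi$. By \ref{basic}(4), if $\chi\asymp a\dt$ and $\chi'\asymp b\dt$ with $a<b$, then $\chi\lesssim\chi'$. In particular $\phi\lesssim\psi+\dt$ and $\psi\lesssim\phi+\dt$. So there is $\dt'$ with
\[
\phi+\dt'\sim\psi+\dt\lesssim\phi+2\dt.
\]
By induction, $l\dt'\lesssim\phi+2l\dt\lesssim(2l+d+1)\dt$ for all $l$. Taking $l$ large, \ref{basic}(4) gives $\dt'\lesssim3\dt$. Therefore $k\dt'\lesssim\phi$ and $k\dt\lesssim\psi$.

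Write $\phi\sim k\dt'+\rho$. The image of $z_1$ under $\dt'$ is $K$-invariant to within $\ep$, and it conjugates $k\dt'$ to $(k+1)\dt'$ to within $\ep$ on $\F$. By \ref{basic}(3), $\phi$ and $\phi+\dt'$ are conjugate to the same accuracy. The same holds for $\psi$ and $\psi+\dt$. Since $\phi+\dt'\sim\psi+\dt$, the lemma follows from \ref{basic}(1).
\end{proof}

\begin{cor}\label{Wunique}
Let $\phi,\psi\in H(A,B)$. Suppose that $\phi\asymp\psi$, or that $B$ has property {\rm(R)} and $\phi\sim_0\psi$. Then $\phi\otimes\id_\cW\sim\psi\otimes\id_\cW$.
\end{cor}

\begin{proof}
The algebra $A\otimes\cW$ is flexible, and $B\otimes\cW$ is equivariantly $\cZ$-stable. In both cases $\phi\otimes\id_\cW\asymp\psi\otimes\id_\cW$, in the second by \ref{average}. Apply \ref{cancel} with $\dt=\psi\otimes\theta_{1/d}$.
\end{proof}

In the next lemma it is essential that the sequence $N$ may be unbounded.

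\begin{lem}\label{Zunique}
Let $\phi,\psi,\chi\in H(A,B)$. Suppose that, for some sequence $N$,
\[
\phi\otimes\id_\cW\sim\psi\otimes\id_\cW,\qquad\phi+\chi\sim\psi+\chi,\qquad\chi\otimes\id_\cW\lesssim\phi\otimes\theta_N.
\]
Then $\phi\otimes\id_{\cZ_0}\sim\psi\otimes\id_{\cZ_0}$.
\end{lem}

\begin{proof}
Put $r_n=1/(2N_n+2)$. By (\ref{arith}) and (\ref{transfer}),
\[
\chi\otimes\iota_r\lesssim\chi\otimes\omega_{2r}\lesssim\phi\otimes\omega_{2Nr}\lesssim\phi\otimes\omega_{1-r}\sim\psi\otimes\omega_{1-r}.
\]
Choose $\rho$ with $\chi\otimes\iota_r+\rho\sim\phi\otimes\omega_{1-r}$. Since $\iota_1\sim\iota_r+\omega_{1-r}$,
\[
\phi\otimes\iota_1\sim(\phi+\chi)\otimes\iota_r+\rho\sim(\psi+\chi)\otimes\iota_r+\rho\sim\psi\otimes\iota_1.\qedhere
\]
\end{proof}

\begin{thm}\label{homotopy}
Suppose that $B$ has property {\rm(R)}. For each $n$, let $(\phi_{n,t})_{t\in[0,1]}$ be a point-norm continuous path of mutually approximately unitarily equivalent homomorphisms $A\to B$. Suppose that
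\[
\lim_{n\to\infty}\sup_t\|\bt_g(\phi_{n,t}(a))-\phi_{n,t}(\af_g(a))\|=0\quad\text{for all }a\in A,\ g\in G.
\]
Then $\phi=(\phi_{n,0})_n$ and $\psi=(\phi_{n,1})_n$ satisfy $\phi\otimes\id_{\cZ_0}\sim\psi\otimes\id_{\cZ_0}$.
\end{thm}

\begin{proof}
Put $\chi=(\bigoplus_{l=1}^{N_n}\phi_{n,l/N_n})_n\in H(A,B)$. If $N$ grows fast enough, the diagonal sums $\phi\oplus\chi$ and $\chi\oplus\psi$ agree in the sequence algebra. Also $\psi\sim_0\phi$ and $\chi\sim_0N\phi$. By \ref{Wunique}, $\phi\otimes\id_\cW\sim\psi\otimes\id_\cW$ and $\chi\otimes\id_\cW\sim\phi\otimes\theta_N$. So \ref{Zunique} applies.
\end{proof}

\section{Kishimoto's conjugacy theorem for separable $C^*$-algebras}

\begin{thm}\label{MT1}
Let $A$ be a separable $C^*$-algebra, and let $\af,\bt\in\Aut(A)$ be asymptotically unitarily equivalent automorphisms with property {\rm(R)}. Then there are an approximately inner automorphism $\sigma$ of $A\otimes\cZ_0\otimes\cK$ and a unitary multiplier $u$ such that
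\[
\af\otimes\id=\Ad u\circ\sigma\circ(\bt\otimes\id)\circ\sigma^{-1}.
\]
\end{thm}

\begin{proof}
Here $G=\Z$. Let $(u_t)$ be a continuous path of unitaries with $\Ad u_t\circ\bt\to\af$. Then $\bt^{(t)}=\Ad u_t^*\circ\af$ converges to $\bt$. Let $A_\af$ and $A_\bt$ denote $A\otimes\cK_G$ with the two actions.

For $\rho\in\Aut(A)$ and $u\in U(M(A))$, let $U$ be the unitary of \ref{conv} for the $\rho$-cocycle generated by $u$, and put $C^\rho_u=\Ad U^*$. By (\ref{untwist}), $C^\rho_u$ intertwines $(\Ad u\circ\rho)\otimes\Ad\lambda$ with $\rho\otimes\Ad\lambda$. It depends point-norm continuously on $\rho$ and $u$. Therefore
\[
\phi_t=C^\bt_{u_t}:A_\af\to A_\bt\quad\text{and}\quad\psi_t=C^\af_{u_t^*}:A_\bt\to A_\af
\]
are asymptotically equivariant paths of inner automorphisms. By \ref{homotopy}, the sequences $(\phi_n\otimes\id_{\cZ_0})_n$ and $(\psi_n\otimes\id_{\cZ_0})_n$ are stationary. Put $D=\cZ_0\otimes\cK_G$. By \ref{intertwine}(1), there are equivariant homomorphisms
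\[
\Phi:A_\af\otimes D\to A_\bt\otimes D,\qquad\Psi:A_\bt\otimes D\to A_\af\otimes D
\]
with $\Phi\sim(\phi_n\otimes\id_D)_n$ and $\Psi\sim(\psi_n\otimes\id_D)_n$. Both are approximately inner.

By \ref{basic}(3), $\Psi=\lim_m\Ad z_m\circ(\psi_m\otimes\id_D)$ for approximately invariant unitaries $z_m$. So, if $m_n\ge n$ grows fast enough,
\[
\Psi\Phi\sim(\Psi\circ(\phi_n\otimes\id_D))_n\sim(\psi_{m_n}\phi_n\otimes\id_D)_n.
\]
The $\af$-cocycle generated by $u_nu_m^*$ is the product of the $\bt^{(m)}$-cocycle generated by $u_n$ and the $\af$-cocycle generated by $u_m^*$. Thus
\[
C^\af_{u_nu_m^*}=\psi_m\circ C^{\bt^{(m)}}_{u_n},
\]
and the last factor converges to $\phi_n$ as $m\to\infty$. Increasing $m_n$, we obtain $\Psi\Phi\sim(C^\af_{u_nu_{m_n}^*}\otimes\id_D)_n$.

As $n\to\infty$, the unitaries $u_nu_t^*$ are approximately central, uniformly in $t\ge n$. Hence the paths $C^\af_{u_nu_t^*}\otimes\id_D$, $t\in[n,m_n]$, satisfy the hypotheses of \ref{homotopy}. They start at the identity, so $\Psi\Phi\otimes\id_{\cZ_0}\sim\id$. By symmetry, $\Phi\Psi\otimes\id_{\cZ_0}\sim\id$. The theorem follows from \ref{intertwine}(2), since $\cZ_0\otimes\cZ_0\cong\cZ_0$ and the action on $\cK_G$ is inner.
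\end{proof}

The factor $\cZ_0$ cannot be omitted, and it cannot be replaced by $\cZ$ or by a UHF-algebra.

\begin{exm}\label{example}
Let $Q$ be the universal UHF-algebra, with trace $\tau$, and let $\rho$ be any automorphism of $Q$ with the Rokhlin property. Put
\[
E=\{x\in C(\N\cup\{\infty\},M_2):x(\infty)\text{ is diagonal}\},\qquad A=E\otimes C([0,1],Q).
\]
Let $\af$ act by $\rho$ on $Q$. Let $\bt=\vartheta\circ\af$, where $\vartheta$ is conjugation by $\diag(e^{2\pi int},1)$ over $(n,t)$ and is the identity over $\infty$. Both $\af$ and $\bt$ have the Rokhlin property. Turning on these unitaries for one $n$ after another shows that $\af$ and $\bt$ are asymptotically unitarily equivalent, by a path starting at $1$. We claim that they are not outer conjugate on $A\otimes\cK$.

Suppose that $\sigma\af\sigma^{-1}=\Ad z\circ\bt$. The primitive ideal space has one open component for each $n\in\N$, and two components over $\infty$ which are not open. The automorphism $\sigma$ respects this division. Let $e\in\cK$ be a minimal projection. The images of $e_{1,1}\otimes1\otimes e$ and $e_{2,2}\otimes1\otimes e$ under $\sigma$ are, in some order, projections $q_1$ and $q_2$ fixed by $\Ad z\circ\bt$, with $q_i(\infty)=e_{i,i}\otimes p_i\ne0$. For each $n$ there is a partial isometry $v_n$ from $q_2(n)$ to $q_1(n)$ fixed by $\Ad z\circ\bt$, because this is so for $\af$. Thus
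\[
v_n=(q_1z)(n)\,\bt(v_n)\,(q_2z)(n)^*.
\]
Since $q_iz\in A\otimes\cK$, the sequence $(q_iz)(n)$ converges in norm to some $e_{i,i}\otimes y_i$, where $y_iy_i^*=p_i$ and $y_i^*y_i=\rho(p_i)$. For large $n$, $v_n$ is close to $e_{1,2}\otimes w_n$ for a partial isometry $w_n$ from $p_2$ to $p_1$, and
\[
\|w_n-e^{2\pi int}y_1\rho(w_n)y_2^*\|\to0.
\]
So, for large $n$, the unitary $x=w_{n+1}w_n^*$ of $p_1C([0,1],Q\otimes\cK)p_1$ satisfies
\[
\|x-e^{2\pi it}y_1\rho(x)y_1^*\|<1.
\]
Let $\Delta(x)$ be the de la Harpe--Skandalis determinant of the path $t\mapsto x(t)+1-p_1(t)$. It is additive, and $\Delta(y_1\rho(x)y_1^*)=\Delta(x)$. Hence $e^{2\pi it}y_1\rho(x)y_1^*x^*$ has determinant $\tau(p_1)$. But this unitary is within $1$ of $p_1$, so its determinant has absolute value at most $\tau(p_1)/3$. This is a contradiction.

Tensoring with $\cZ$ or with a UHF-algebra only changes $\rho$, so the claim remains true in those cases.
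\end{exm}

\section{Existence of approximately equivariant homomorphisms}

\begin{df}
A homomorphism $\sigma:A\to B$ of $G$-algebras is \emph{weakly equivariant} if $\sigma_g=\bt_g\sigma\af_g^{-1}$ is approximately unitarily equivalent to $\sigma$ for every $g\in G$. It is \emph{divisible} if, for every $d\ge1$, there is a weakly equivariant $\sigma^{(d)}:A\to B$ with $d\sigma^{(d)}\sim_0\sigma$.
\end{df}

The sum of the $\sigma_g$ over a F\o lner set is equivariant except at the boundary. The next lemma repairs the boundary by using a small part of the interior.

\begin{lem}\label{exist}
Let $A$ be saturated and flexible. Let $\F\subset A$ and $K\subset G$ be finite, and let $\ep>0$. There is an integer $N\ge1$ satisfying the following. For every weakly equivariant $\sigma:A\to B$, there is a homomorphism $\Phi:A\to B\otimes\cK(\ell^2G)$ such that $\Phi\sim_0N\sigma$ and
\[
\|\bt_s(\Phi(a))-\Phi(\af_s(a))\|<\ep\quad\text{for all }a\in\F\text{ and }s\in K.
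\]
\end{lem}

\begin{proof}
We may assume that $\F$ is in the unit ball and that $1\in K=K^{-1}$. It suffices to obtain the bound $25\ep$. Put $\F_1=\bigcup_{s\in K}\af_s(\F)$. Take $k$ and $z_t\in1+M_{k+1}(A)$ satisfying (\ref{flex}) for $\F_1$. For $a\in\F_1$, put
\[
y^a(t)=z_t\diag(a,\dots,a,0)z_t^*-\diag(a,\dots,a,ta).
\]
Then $y^a(0)=0$ and $\|y^a(1)\|<\ep$. Moreover,
\begin{equation}\label{e1}
\|\af_s(y^a(t))-y^{\af_s(a)}(t)\|\le2\ep\quad\text{for }a\in\F,\ s\in K.
\end{equation}
There are $f_1,\dots,f_J\in C_0((0,1))_+$ with $\sum_lf_l^2\le1$, and points $t_l$, such that
\begin{equation}\label{e2}
\Big\|y^a(t)-\sum_lf_l(t)^2y^a(t_l)\Big\|<2\ep\quad\text{for }a\in\F_1,\ t\in[0,1].
\end{equation}
Choose an integer $m>1/\ep$ such that $|f_l(t)-f_l(t')|<\ep/J$ whenever $|t-t'|\le1/m$. Choose a finite set $L\subset G$ such that the unit vector $\xi=|L|^{-1/2}1_L$ satisfies $\|\lambda_s\xi-\xi\|<\ep/J$ for $s\in K$.

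For a finite set $F\subset G$, define $h:G\to[0,1]$ by $h=1$ on $F$, $h=1-i/m$ on $K^iF\setminus K^{i-1}F$ for $1\le i\le m$, and $h=0$ elsewhere. Then $|h(sg)-h(g)|\le1/m$ for $s\in K$. Put $\partial=\{g:0<h(g)<1\}$ and $X=L^{-1}\partial$.

If $F$ is sufficiently invariant, it contains at least $|F|/(2|KL|^2)$ disjoint right translates of $KL$, while $|\partial|/|F|$ is as small as we please. So we can fix $F$ and elements $c(x,i)\in G$, for $x\in X$ and $1\le i\le k$, such that
\begin{equation}\label{e3}
\text{the sets }KL\,c(x,i)\text{ are mutually disjoint subsets of }F.
\end{equation}
Put $N=|F|$.

Now let $\sigma$ be given. The homomorphism
\[
\Pi:A\to M(B\otimes\cK(\ell^2G)),\qquad\Pi(a)=\sum_g\sigma_g(a)\otimes e_{g,g},
\]
is equivariant. We regard functions on $G$ as diagonal multipliers, which commute with $\Pi(A)$. Put $I=1_F$ and $P=1_\partial$. For unitaries $v_q\in M(B)$, $q\in G$, to be chosen below, define
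\[
S_i=\sum_{g\in\partial}\sum_{x\in X}\xi(gx^{-1})\,\bt_g(v_{x^{-1}c(x,i)})\otimes e_{gx^{-1}c(x,i),\,g},\qquad1\le i\le k.
\]
By (\ref{e3}), the row index of a non-zero term determines $x$, $i$ and $g$. Also $\sum_{x\in X}\xi(gx^{-1})^2=1$ for $g\in\partial$. Hence $S_i^*S_{i'}=\dt_{i,i'}P$ and $IS_i=S_i$. So the row $T=(S_1,\dots,S_k,P)$ satisfies $T^*T=P\otimes1_{k+1}$.

If $\Ad v_q\circ\sigma$ is close to $\sigma_q$ on $\af_g^{-1}(\F_1)$, then $\Ad\bt_g(v_q)\circ\sigma_g$ is close to $\sigma_{gq}$ on $\F_1$. Only finitely many $g$ and $q$ occur. So we can choose the $v_q$ such that the commutators $[S_i,\Pi(a)]$, $a\in\F_1$, are as small as we wish.

Put $T_l=Tf_l(h)$. For $s\in K$, the element $\bt_s(S_if_l(h))-S_if_l(h)$ is given by the formula for $S_i$, with $g$ running over $G$ and with $\xi(gx^{-1})$ replaced by
\[
f_l(h(s^{-1}g))\,\xi(s^{-1}gx^{-1})-f_l(h(g))\,\xi(gx^{-1}).
\]
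By (\ref{e3}), the non-zero terms still lie in distinct rows, also for different $i$. Each column has norm at most $2\ep/J$. Including the last entry of $T_l$, we obtain
\begin{equation}\label{e4}
\|\bt_s(T_l)-T_l\|\le3\ep/J.
\end{equation}

For a function $y:[0,1]\to M_{k+1}(\tilde A)$, write $\Pi[y]=\sum_{g\in\partial}\sigma_g(y(h(g)))\otimes e_{g,g}$, where $\sigma_g$ is extended unitally and applied entrywise. Then $Z=T\,\Pi[z]\,T^*+1-TT^*$ is a unitary. Define
\[
\Phi(a)=Z\,I\,\Pi(a)\,Z^*.
\]
This homomorphism is unitarily equivalent to $\bigoplus_{g\in F}\sigma_g$, so $\Phi\sim_0N\sigma$. For $a\in\F_1$, up to an error controlled by the commutators $[S_i,\Pi(a)]$,
\begin{align*}
\Phi(a)&\approx\Big(I-\sum_iS_iS_i^*\Big)\Pi(a)+T\,\Pi[z\diag(a,\dots,a,0)z^*]\,T^*\\
&\approx h\,\Pi(a)+T\,\Pi[y^a]\,T^*.
\end{align*}
Choose the $v_q$ so that the total error is less than $\ep$. By (\ref{e2}),
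\begin{equation}\label{e5}
\Big\|\Phi(a)-h\,\Pi(a)-\sum_lT_l\,\Pi(y^a(t_l))\,T_l^*\Big\|<3\ep.
\end{equation}
Let $a\in\F$ and $s\in K$. Apply $\bt_s$ to (\ref{e5}), and compare with (\ref{e5}) for $\af_s(a)$. Replacing $\bt_s(h)$ by $h$ costs at most $\ep$. Replacing all $\bt_s(T_l)$ by $T_l$ costs at most $12\ep$, by (\ref{e4}). Since $\sum_lT_lT_l^*\le1$, the use of (\ref{e1}) costs at most $2\ep$. The total is less than $25\ep$.
\end{proof}

\begin{thm}\label{general}
Let $A$ and $B$ be saturated, flexible, equivariantly $\cZ$-stable $G$-algebras with property {\rm(R)}. Then every divisible weakly equivariant isomorphism $\sigma:A\to B$ is approximately unitarily equivalent to the isomorphism of a cocycle conjugacy.
\end{thm}

\begin{proof}
Apply \ref{exist} along increasing finite sets and tolerances tending to zero, and let $N_n$ be the resulting integers. Using $\sigma^{(dN_n)}$ at the $n$-th step, we obtain $\dt_d\in H(A,B)$ with $d\dt_d\sim_0\sigma$. By \ref{average} and \ref{cancel},
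\begin{equation}\label{uniq}
\phi,\psi\in H(A,B)\text{ and }\phi\sim_0\sigma\sim_0\psi\quad\text{imply}\quad\phi\sim\psi.
\end{equation}
In particular, $\dt_1$ is stationary. By \ref{intertwine}(1) and the identifications in \ref{conv}, there is an equivariant homomorphism $\Phi:A\to B$ with $\Phi\sim_0\sigma$.

Composing the $\sigma^{(d)}$ with $\sigma^{-1}$ shows that $\sigma^{-1}$, $\id_A$ and $\id_B$ are also divisible. So there is an equivariant $\Psi:B\to A$ with $\Psi\sim_0\sigma^{-1}$. By (\ref{uniq}) for the two identity maps, $\Psi\Phi\sim\id_A$ and $\Phi\Psi\sim\id_B$. Apply \ref{intertwine}(2).
\end{proof}

\begin{thm}\label{MT2}
Let $\af$ and $\bt$ be actions of a countable amenable group $G$ on separable $C^*$-algebras $A$ and $B$, both with property {\rm(R)}. For an isomorphism $\sigma:A\otimes\cW\otimes\cK\to B\otimes\cW\otimes\cK$, the following are equivalent:

{\rm(1)} $\sigma\circ(\af_g\otimes\id)\circ\sigma^{-1}$ is approximately unitarily equivalent to $\bt_g\otimes\id$ for every $g\in G$;

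{\rm(2)} $\af\otimes\id$ and $\bt\otimes\id$ are cocycle conjugate by an isomorphism approximately unitarily equivalent to $\sigma$.

In particular, if $A=B$ and each $\af_g$ is approximately unitarily equivalent to $\bt_g$, then $\af\otimes\id$ and $\bt\otimes\id$ are cocycle conjugate by an approximately inner automorphism.
\end{thm}

\begin{proof}
Clearly (2) implies (1). For the converse, we may replace $\cK$ by $\cK_G$, since this is a cocycle perturbation. The two algebras are then saturated, flexible and equivariantly $\cZ$-stable. The maps $\sigma\circ(\id_A\otimes\theta_{1/d})$ show that $\sigma$ is divisible. So \ref{general} applies.
\end{proof}

\section{Classification of actions with property (R)}

\begin{NN}\label{GS}
We recall three results of \cite[Sections 3 and 5]{GS1}. Let $A$ and $E$ be $G$-algebras, with $\bt$ the action on $E$. A \emph{cocycle representation} is a homomorphism $\pi:A\to M(E^s)$ together with a $\bt$-cocycle $u$ such that $\Ad u_g\circ\bt_g\circ\pi=\pi\circ\af_g$. Let $\chi:A\to E$ be equivariant, and let $\Theta=\chi\otimes1:A\to M(E^s)$ be its infinite repeat.

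(a) The representation $(\Theta,1)$ is \emph{absorbing} provided the following holds. For every $(\pi,u)$ and every $b\in E^s$, there are finite columns $c$ over $E^s$ such that $c^*\Theta(a)c$ and $c^*\bt_g(c)$ approximate $b^*\pi(a)b$ and $b^*u_g\bt_g(b)$ arbitrarily well, on any given finite sets of $a$ and $g$.

(b) If $(\Theta,1)$ is absorbing and $\phi,\psi:A\to E$ are equivariant homomorphisms with the same $KK^G$-class, then $\Ad z_n\circ(\phi\oplus\Theta)\to\psi\oplus\Theta$ for some approximately invariant unitaries $z_n\in1+M_2(E^s)$.

(c) If $(\Theta,1)$ is absorbing, then every element of $KK^G(A,E)$ is the class of a pair $((\pi,u),(\Theta,1))$ with $\pi(a)-\Theta(a)\in E^s$ and $u_g-1\in E^s$ for all $a$ and $g$.

We also use the non-equivariant absorption theorem (\cite{DE}, \cite{EK}). If $A$ is stable, simple and nuclear and $\chi(A)$ is full in $E$, then for every homomorphism $\pi:A\to M(E^s)$ there are isometries $V_n\in M(E^s)$ with
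\begin{equation}\label{absorb}
\|\Theta(a)V_n-V_n\pi(a)\|\to0\quad\text{for all }a\in A.
\end{equation}
\end{NN}

\begin{lem}\label{absorbing}
If $A$ is stable, simple and nuclear, $E$ has property {\rm(R)}, and $\chi(A)$ is full in $E$, then $(\Theta,1)$ is absorbing.
\end{lem}

\begin{proof}
We verify \ref{GS}(a). Take a family as in \ref{DR}, and let $x_g$ now denote its first columns. Let $V=V_n$ be as in (\ref{absorb}), and put $V^{(g)}=\bt_g(V)u_g^*$. For large $n$, the isometries $V^{(g)}$ with $x_g\neq0$ approximately intertwine $\pi$ and $\Theta$. Also $\bt_s(V^{(g)})=V^{(sg)}u_s$. Put $c=\sum_gx_gV^{(g)}b$, which is a column over $E^s_\infty$. By (\ref{R1})--(\ref{R3}),
\begin{gather*}
c^*\Theta(a)c=\sum_gx_g^*x_g\,b^*V^{(g)*}\Theta(a)V^{(g)}b\approx b^*\pi(a)b,\\
c^*\bt_s(c)\approx c^*\sum_gx_gV^{(g)}u_s\bt_s(b)=b^*u_s\bt_s(b).
\end{gather*}
A late term of a sequence representing $c$ has the required properties.
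\end{proof}

\begin{df}
Define $KK^G(A,B^s_\infty)$ as the inductive limit of the groups $KK^G(A,E)$ over the separable invariant subalgebras $E\subset B^s_\infty$. Each $\phi\in H(A,B)$ has a class $[\phi]_\infty$ in this group. It is additive in $\phi$ and, by \ref{basic}(3), invariant under $\sim$. For $\kappa\in KK^G(A,B)$, let $\kappa_\infty$ be its image under the constant embedding. We write Kasparov products from left to right.
\end{df}

\begin{lem}\label{KKunique}
Let $A$ and $B$ be saturated, simple and nuclear, and suppose that $B$ has property {\rm(R)}. Let $\Omega:A\to B$ be a non-zero equivariant homomorphism, and let $\phi,\psi\in H(A,B)$ satisfy $[\phi]_\infty=[\psi]_\infty$.

{\rm(1)} There is a sequence $N$ with $\phi+N\Omega\sim\psi+N\Omega$.

{\rm(2)} If $\phi\otimes\id_\cW\sim\Omega\otimes\id_\cW\sim\psi\otimes\id_\cW$, then $\phi\otimes\id_{\cZ_0}\sim\psi\otimes\id_{\cZ_0}$.
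\end{lem}

\begin{proof}
Let $E_0\subset B^s_\infty$ be a separable invariant subalgebra over which the classes of $\phi$ and $\psi$ agree. Let $e=(e_n)$ be strictly positive in $E_0$. Take non-zero positive contractions $a,a'\in A$ with $a'a=a$. Since $B$ is simple, $e_n$ is within $1/n$ of a sum $\sum_{l=1}^{N_n}c_l^*\Omega(a)c_l$. The columns $(\Omega(a)^{1/2}c_l)_l$ form a bounded sequence on which $\chi(a')$ acts as the identity, where $\chi=N\Omega$. So $E_0$ lies in the closed ideal $I$ of $B^s_\infty$ generated by $\chi(A)$.

Let $D\subset F(B)$ be a separable unital invariant subalgebra containing families which witness property (R). Choose increasing separable invariant subalgebras $E_i\subset I$, $i\ge1$, containing $E_0$ and $\chi(A)$, as follows. We require that $E_i$ lie in the ideal of $E_{i+1}$ generated by $\chi(A)$, and that $E_{i+1}$ contain the image of $D\otimes_{\max}E_i$ under (\ref{reindex}). Let $E$ be the closure of the union. Then $\chi(A)$ is full in $E$. Also $D$ maps unitally and equivariantly into $F(E)$, so $E$ has property (R).

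By \ref{absorbing}, \ref{GS}(b) applies. Each unitary in \ref{GS}(b) is close to one which is supported in a finite matrix corner. So, to any given accuracy, $\phi+k\chi$ and $\psi+k\chi$ are conjugate by an approximately invariant unitary for all large integers $k$. By \ref{basic}(1), statement (1) holds for the sequence $(nN_n)_n$.

In (2) we have $N\Omega\otimes\id_\cW\sim\phi\otimes\theta_N$, so \ref{Zunique} applies.
\end{proof}

For an action $\af$ on $\cW\otimes\cK$, define the character $\mathrm{mod}(\af):G\to(0,\infty)$ by $\tau\circ\af_g=\mathrm{mod}(\af)(g)\,\tau$.

\begin{thm}\label{MT3}
Let $G$ be a countable torsion free amenable group. Two strongly outer actions $\af$ and $\bt$ of $G$ on $\cW\otimes\cK$ are cocycle conjugate if and only if $\mathrm{mod}(\af)=\mathrm{mod}(\bt)$. The same holds for every countable amenable group if both actions are $KK^G$-equivalent to zero.
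\end{thm}

\begin{proof}
The character is clearly an invariant. If $G$ is torsion free and amenable, a $G$-algebra which is $KK$-equivalent to zero is $KK^G$-equivalent to zero \cite[Theorem 8.5]{MN}. So it suffices to prove the second statement.

Both actions have property (R) by \ref{examples}(3), and they are equivariantly $\cZ$-stable by \cite{Sz2}. An action on a stable algebra is cocycle conjugate to its stabilization \cite[Proposition 1.4]{GS2}, so we may assume that both are saturated. By \ref{KKunique}(1), with $\phi=\Omega=\id$ and $\psi=0$, they are flexible. If the characters agree, then by \ref{WZ} all the $\theta_{1/d}$ are weakly equivariant from $\af$ to $\bt$. So \ref{general} applies to the identity map.
\end{proof}

\begin{lem}\label{KKexist}
Let $A$, $B$ and $\Omega$ be as in \ref{KKunique}. Suppose that $B$ is equivariantly $\cZ$-stable and that $\Omega$ factors equivariantly through a $G$-algebra of the form $A'\otimes\cW$. Put $C=\cK_G\otimes\cZ_0\otimes\cZ_0\otimes\cK_G$. Then, for every $\kappa\in KK^G(A,B)$, there is an equivariant homomorphism $\Phi:A\otimes C\to B\otimes C$ with
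\[
[\Phi]_\infty=(\kappa\otimes1_C)_\infty\quad\text{and}\quad\Phi\otimes\id_\cW\sim\Omega\otimes\id_C\otimes\id_\cW.
\]
\end{lem}

\begin{proof}
Let $\Theta=\Omega\otimes1$. By \ref{absorbing} and \ref{GS}(c), $\kappa$ is the class of a pair $((\pi,u),(\Theta,1))$. Let $P_n$ be the projection onto the first $n$ summands of $\Theta$, and put $P=(P_n)\in M(B^s)_\infty$. Since $1-P$ annihilates the constant sequences from $B^s$, the projection $P$ commutes with $\pi(A)$ and with all $u_g$, and the pair is degenerate on $1-P$. Therefore $\kappa_\infty$ is the difference of the classes of the cocycle morphisms $(P\pi,u)$ and $(P\Theta,1)$ into $B^s_\infty$. The second class is zero, because $P\Theta$ factors through $A'\otimes\cW$.

Let $V=(V_n)$ be as in (\ref{absorb}). Choose $N$ so large that $P'=(P_{N_n})$ acts as the identity on $VP\pi(A)$. Then $P'VP$ shows that $P\pi\lesssim_0N\Omega$.

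Put $\Omega_1=\Omega\otimes\id_{\cK_G}$ and $\phi=\Ad U^*\circ(P\pi\otimes\id_{\cK_G})$, with $U$ as in (\ref{untwist}). Then $\phi$ is equivariant, $[\phi]_\infty=(\kappa\otimes1)_\infty$, and $\phi\lesssim_0N\Omega_1$. By \ref{average}, after multiplying $N$ by a constant, $\phi\lesssim N\Omega_1$. Put $r_n=1/(2nN_n)$ and
\[
\psi=\phi\otimes\iota_r+\Omega_1\otimes\iota_1.
\]
We have $\phi\otimes\iota_1\sim\phi\otimes\iota_r+\phi\otimes\omega_{1-r}$, and maps which factor through a tensor product with $\cW$ have class zero. Hence $[\psi]_\infty=(\kappa\otimes1)_\infty$. For each integer $l$, we have $2lN_nr_n<1$ for large $n$, so (\ref{arith}) gives
\[
l(\phi\otimes\iota_r)\lesssim\Omega_1\otimes\omega_{2lNr}\lesssim\Omega_1\otimes\iota_1.
\]
Thus $\psi\asymp\Omega_1\otimes\iota_1$. By \ref{Wunique}, $\psi\otimes\id_\cW\sim\Omega_1\otimes\id_{\cZ_0}\otimes\id_\cW$.

Every reindexing of $\psi$ has the same two properties. By \ref{KKunique}(2), $\psi\otimes\id_{\cZ_0}$ is stationary. Now \ref{intertwine}(1) gives $\Phi$.
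\end{proof}

\begin{NN}\label{cones}
Denote by $\tilde T(A)$ the cone of densely defined lower semicontinuous traces on $A$. If $A$ is simple, separable and nuclear, then $A\otimes\cW\otimes\cK$ is $KK$-contractible and has finite nuclear dimension \cite{CE}. For two such algebras, every isomorphism of the topological cones $\tilde T$ is induced by an isomorphism of the algebras \cite{EGLN}. Two non-zero homomorphisms between them which induce the same isomorphism of cones are approximately unitarily equivalent (\cite{EGLN}, \cite{Sz3}). If the cones are zero, both algebras are $\mathcal O_2\otimes\cK$, and these statements are part of the Kirchberg--Phillips theorem.
\end{NN}

\begin{thm}\label{MT4}
Let $\af$ and $\bt$ be actions of a countable amenable group $G$ on simple separable nuclear $C^*$-algebras $A$ and $B$, both with property {\rm(R)}. The following are equivalent:

{\rm(1)} $\af\otimes\id_{\cZ_0\otimes\cK}$ and $\bt\otimes\id_{\cZ_0\otimes\cK}$ are cocycle conjugate;

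{\rm(2)} $\af$ and $\bt$ are $KK^G$-equivalent, and there is an equivariant isomorphism of topological cones $\tilde T(B)\to\tilde T(A)$.

Moreover, the cocycle conjugacy can be chosen to induce the given isomorphism of cones.
\end{thm}

\begin{proof}
Since $\cZ_0\otimes\cK$ is $KK$-equivalent to $\mathbb C$ and has a unique trace up to scalars, (1) implies (2).

Assume (2). By \ref{cones}, the isomorphism of cones is induced by an isomorphism $A\otimes\cW\otimes\cK\to B\otimes\cW\otimes\cK$, and this isomorphism is weakly equivariant. By \ref{MT2} and \ref{conv}, the isomorphism of cones is then induced by an equivariant isomorphism $\Sigma:A\otimes\cW\otimes\cK_G\to B\otimes\cW\otimes\cK_G$.

Put $A_1=A\otimes\cZ_0\otimes\cK_G$ and $B_1=B\otimes\cZ_0\otimes\cK_G$. Composing $\Sigma$ and $\Sigma^{-1}$ with the maps $p$ and $j$ of \ref{WZ} gives equivariant homomorphisms $\Omega:A_1\to B_1$ and $\Omega':B_1\to A_1$ which induce mutually inverse maps on traces.

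Apply \ref{KKexist} to $\Omega$ and an invertible class in $KK^G(A_1,B_1)$, and also to $\Omega'$ and the inverse class. We obtain equivariant homomorphisms $\Phi$ and $\Psi$ between $A_1\otimes C$ and $B_1\otimes C$, and an invertible class $\kappa$, with $[\Phi]_\infty=\kappa_\infty$ and $[\Psi]_\infty=(\kappa^{-1})_\infty$. Then
\[
[\Psi\Phi]_\infty=\Psi_*(\kappa_\infty)=\kappa\times[\Psi]_\infty=\kappa\times(\kappa^{-1})_\infty=[\id]_\infty.
\]
Since $\Phi\otimes\id_\cW\sim\Omega\otimes\id_C\otimes\id_\cW$, the map $\Phi$ induces the given isomorphism of cones. Likewise $\Psi$ induces its inverse. By \ref{cones}, $\Psi\Phi\otimes\id_\cW\sim_0\id$. By \ref{Wunique} and $\cW\otimes\cW\cong\cW$, it follows that $\Psi\Phi\otimes\id_\cW\sim\id$.

Now \ref{KKunique}(2), with the identity map in place of $\Omega$, gives $\Psi\Phi\otimes\id_{\cZ_0}\sim\id$. By symmetry, $\Phi\Psi\otimes\id_{\cZ_0}\sim\id$. By \ref{intertwine}(2), $\Phi\otimes\id_{\cZ_0}$ is approximately unitarily equivalent to the isomorphism of a cocycle conjugacy. Since $\cZ_0\otimes\cZ_0\cong\cZ_0$, this proves (1) and the last statement.
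\end{proof}

\begin{thebibliography}{99}
\bibitem{CDS} J. Castillejos, B. Debets and G. Szab\'o, \emph{A homotopy rigidity theorem for $\cZ_0$-stable $C^*$-algebras}, preprint, 2025.
\bibitem{CE} J. Castillejos and S. Evington, \emph{Nuclear dimension of simple stably projectionless $C^*$-algebras}, Anal. PDE 13 (2020).
\bibitem{DE} M. Dadarlat and S. Eilers, \emph{On the classification of nuclear $C^*$-algebras}, Proc. London Math. Soc. 85 (2002).
\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{The classification of simple separable $KK$-contractible $C^*$-algebras with finite nuclear dimension}, J. Geom. Phys. 158 (2020).
\bibitem{EK} G. A. Elliott and D. Kucerovsky, \emph{An abstract Voiculescu--Brown--Douglas--Fillmore absorption theorem}, Pacific J. Math. 198 (2001).
\bibitem{EvK} D. E. Evans and A. Kishimoto, \emph{Trace scaling automorphisms of certain stable AF algebras}, Hokkaido Math. J. 26 (1997).
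\bibitem{Ga} J. Gabe, \emph{A new proof of Kirchberg's $\mathcal O_2$-stable classification}, J. Reine Angew. Math. 761 (2020).
\bibitem{GS1} J. Gabe and G. Szab\'o, \emph{The stable uniqueness theorem for equivariant Kasparov theory}, Amer. J. Math. (2025); arXiv:2202.09809.
\bibitem{GS2} J. Gabe and G. Szab\'o, \emph{The dynamical Kirchberg--Phillips theorem}, Acta Math. 232 (2024).
\bibitem{Gar} E. Gardella, \emph{A classification theorem for amenable, strongly outer actions}, arXiv:2612.11494.
\bibitem{GL} G. Gong and H. Lin, \emph{On classification of non-unital amenable simple $C^*$-algebras, II}, J. Geom. Phys. 158 (2020).
\bibitem{K} A. Kishimoto, \emph{Automorphisms of $A\mathbb T$ algebras with the Rohlin property}, J. Operator Theory 40 (1998).
\bibitem{KK} A. Kishimoto and A. Kumjian, \emph{Simple stably projectionless $C^*$-algebras arising as crossed products}, Canad. J. Math. 48 (1996).
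\bibitem{L} H. Lin, \emph{Kishimoto's conjugacy theorems in simple $C^*$-algebras of tracial rank one}, arXiv:1305.4994.
\bibitem{LP} H. Lin and N. C. Phillips, \emph{Approximate unitary equivalence of homomorphisms from $\mathcal O_\infty$}, J. Reine Angew. Math. 464 (1995).
\bibitem{M} H. Matui, \emph{$\Z$-actions on AH algebras and $\Z^2$-actions on AF algebras}, Comm. Math. Phys. 297 (2010).
\bibitem{MS} H. Matui and Y. Sato, \emph{$\cZ$-stability of crossed products by strongly outer actions II}, Amer. J. Math. 136 (2014).
\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).
\bibitem{N1} N. Nawata, \emph{Trace scaling automorphisms of the stabilized Razak--Jacelon algebra}, Proc. London Math. Soc. 118 (2019).
\bibitem{N2} N. Nawata, \emph{Equivariant Kirchberg--Phillips type absorption for the Razak--Jacelon algebra}, J. Funct. Anal. 285 (2023).
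\bibitem{N3} N. Nawata, \emph{Strongly outer actions of certain torsion-free amenable groups on the Razak--Jacelon algebra}, available on arXiv.
\bibitem{N4} N. Nawata, \emph{Aperiodic automorphisms of the Razak--Jacelon algebra}, arXiv:2610.17543.
\bibitem{O} A. Ocneanu, \emph{Actions of discrete amenable groups on von Neumann algebras}, Lecture Notes in Math. 1138, Springer, 1985.
\bibitem{OW} D. Ornstein and B. Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. 48 (1987).
\bibitem{Ra} S. Razak, \emph{On the classification of simple stably projectionless $C^*$-algebras}, Canad. J. Math. 54 (2002).
\bibitem{Rob} L. Robert, \emph{Classification of inductive limits of 1-dimensional NCCW complexes}, Adv. Math. 231 (2012).
\bibitem{Ror} M. R\o rdam, \emph{The stable and the real rank of $\cZ$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004).
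\bibitem{Sch} C. Schafhauser, \emph{KK-rigidity of simple nuclear $C^*$-algebras}, arXiv:2408.02745.
\bibitem{Sz1} G. Szab\'o, \emph{On a categorical framework for classifying $C^*$-dynamics up to cocycle conjugacy}, J. Funct. Anal. 280 (2021).
\bibitem{Sz2} G. Szab\'o, \emph{Equivariant property (SI) revisited}, Anal. PDE 14 (2021).
\bibitem{Sz3} G. Szab\'o, \emph{The classification of Rokhlin flows on $C^*$-algebras}, Comm. Math. Phys. 382 (2021).
\end{thebibliography}

\end{document}
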